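\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{a4wide}
\usepackage{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\H{\mathbf{H}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\AA{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\MM{\mathcal{M}}
\def\im{\operatorname{Im}}
\def\llp{(\kern-0.15em(}
\def\rrp{)\kern-0.15em)}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{df}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\makeatletter
\let\c@equation\c@subsubsection
\makeatother

\title{A short proof of the unbounded denominators theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

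\begin{abstract}
We give a short proof of the theorem of Calegari, Dimitrov and Tang that a
modular form with integral Fourier coefficients on a finite index subgroup of
$\SL_2(\Z)$ is a congruence form. The analysis consists of Jensen's inequality
on a single horizontal line, and the group theory of row operations and
Dirichlet's theorem on primes in progressions. No use is made of
uniformization, Nevanlinna theory, amalgams, group cohomology, or the
congruence subgroup property.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

The purpose of this paper is to give an elementary proof of the theorem below.
Throughout, $q = e^{2\pi i\tau}$.

\begin{theorem}[Calegari--Dimitrov--Tang] \label{main}
Let $f$ be a holomorphic function on the upper half plane $\H$ which transforms
with weight $k \in \Z$ under a subgroup of finite index in $\SL_2(\Z)$ and is
meromorphic at all cusps. If $f \in \Z\llbracket q^{1/N}\rrbracket$ for some
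integer $N \ge 1$, then $f$ transforms with weight $k$ under a congruence
subgroup.
\end{theorem}

This is \cite[Theorem~1.0.1]{CDT}. That paper takes $q = e^{\pi i\tau}$, which
makes no difference since $N$ is arbitrary. The theorem says that a
noncongruence form with rational coefficients has unbounded denominators, a
phenomenon discovered by Atkin and Swinnerton-Dyer~\cite{ASD}. See
Fres\'an~\cite{Fresan} for the history.

The proof in \cite{CDT} has two halves. The analytic half shows that, at level
$M$, the modular functions with bounded denominators have degree $O(\log M)$
over the congruence ones. It combines a refinement of Andr\'e's algebraicity
criterion~\cite{Andre}, the explicit uniformization of
$\C \smallsetminus \mu_M$, and a uniform estimate in Nevanlinna theory
\cite[\S\S~2, 5, 6]{CDT}. The algebraic half shows that the dilates $f(p\tau)$
of a counterexample would violate this bound. It builds on work of
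Serre~\cite{Thompson} and Berger~\cite{Berger}, and uses the amalgam structure
and the congruence subgroup property of $\SL_2(\Z[1/p])$
\cite{Mennicke,Serre}, together with an enhanced form of Ihara's lemma
\cite[\S~4]{CDT}.

The algebraicity criterion has since been sharpened by Bost and
Charles~\cite{BC}, and it has a simple proof by a box principle
\cite[Appendix~B]{CDT24}. The most recent treatment we know, Guo's quantitative
version of the theorem~\cite{Guo}, uses this box principle and still relies on
the uniformization, the Nevanlinna estimate and the Ihara lemma.

We keep the plan of \cite{CDT}, which is to play a logarithmic bound against
dilates, and we keep the box principle. The other ingredients just listed are
replaced by Lemma~\ref{leading} in the first half, and by
Propositions~\ref{stable} and~\ref{criterion} in the second. Beyond textbook
facts about modular forms and holomorphic functions, we quote two results:
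Dirichlet's theorem on primes in arithmetic progressions, and the classical
integrality of congruence forms (Theorem~\ref{shimura}).

\subsection{An outline of the argument}

Put
$$
T = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
U = \begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}.
$$
After a routine reduction, $f$ has weight zero, lies in
$\Z\llbracket q\rrbracket$, and is fixed by $T$ and by some power $U^M$. The
integer $M$ serves as our notion of level.

\subsubsection{A second cusp makes leading coefficients small}
A cusp form for $T$ and $U^M$ which vanishes to high order at $i\infty$ is also
very small near the equivalent cusp $-1/M$. By Jensen's inequality, its leading
coefficient is then exponentially small in the order of vanishing. A nonzero
integer cannot be small, and a count of integral forms gives the logarithmic
bound (\S~\ref{sec:bound}). This is the overconvergence of \cite[\S~1.1]{CDT},
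observed directly on $\H$. The count is the dynamic box principle of Perelli
and Zannier~\cite{PZ}, which is combined with Jensen's formula in
\cite[Appendix~B]{CDT24} and \cite[\S~3.1]{Guo}.

We also point out that Dimitrov has proved a converse theorem requiring only
integral coefficients and one functional equation, as reported in~\cite{BLZ}.
Such a functional equation gives modularity under the same two matrices $T$
and $U^M$. We have not seen his proof, and it may overlap with
\S~\ref{sec:bound}.

\subsubsection{The dilates of $f$ give nothing new}
Let $\CC$ be the field of all congruence modular functions. In \cite{CDT} one
dilates once by each of many primes, and must prove that each dilate enlarges
the field. We dilate repeatedly by one integer $n$, and the logarithmic bound
shows that the field eventually stops growing. From this it follows formally
that $\CC(f)$ is stable under $\SL_2(\Q)$ (\S~\ref{sec:dilates}).

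\subsubsection{Bottom rows}
In particular $f(n^2\tau)$ is a polynomial in $f$ over $\CC$. For
$\gamma \in \SL_2(\Z)$, the function $f\circ\gamma$ depends only on the bottom
row $(c,d)$ of $\gamma$. The polynomial relation allows us to remove certain
powers of $n$ from $c$, and Dirichlet's theorem then reduces every bottom row
in a suitable $\Gamma_1(N)$ to $(0,1)$ (\S~\ref{sec:rows}). This use of
Dirichlet's theorem is borrowed from the computation of Mennicke symbols
\cite{BMS,Mennicke,Serre}, although no result of those papers is needed.

\subsection{Notation}

A \emph{modular function} is a meromorphic function on $\H$ which is invariant
under some finite index subgroup of $\SL_2(\Z)$ and meromorphic at the cusps.
These functions form a field $\MM$, and those fixed by some congruence subgroup
form a subfield $\CC \supset \C(j)$. Each $f \in \MM$ has a finite
$\SL_2(\Z)$-orbit, and so is algebraic over $\C(j)$.

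If $\sigma$ is an integral matrix of determinant $n>0$, then
$\sigma\Gamma(nL)\sigma^{-1} \subset \Gamma(L)$ for all $L \ge 1$. Thus
conjugating by $\sigma$ and intersecting with $\SL_2(\Z)$ preserves both the
class of finite index subgroups and the class of congruence subgroups.
Consequently $\GL_2^+(\Q)$ acts on the right on $\MM$ by
$f \mapsto f\circ\sigma$, and this action preserves $\CC$.

As usual, $\Gamma_1(M)$ is the group of matrices in $\SL_2(\Z)$ with bottom row
congruent to $(0,1)$ modulo $M$, and $\Delta \in q + q^2\Z\llbracket q\rrbracket$
is the discriminant form. For a cusp form $F$ of weight $k$ on a finite index
subgroup we write
$$
\|F\| := \sup_{\tau\in\H}\ (\im\tau)^{k/2}\,|F(\tau)| < \infty .
$$
This norm satisfies $\|FG\| \le \|F\|\,\|G\|$.

\section{The dimension bound} \label{sec:bound}

\begin{df}
For $M \ge 1$, let $\AA_M$ be the ring of modular functions which are
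holomorphic on $\H$, are fixed by $T$ and $U^M$, and have Fourier expansion in
$\Z\llp q\rrp$.
\end{df}

The index of the stabilizer of an element of $\AA_M$ is not restricted in
advance. Nevertheless we have the following bound, which takes the place of the
$O(N^3\log N)$ bound of \cite{CDT}.

\begin{theorem} \label{bound}
There is an absolute constant $C$ such that, if $g_1,\ldots,g_m \in \AA_M$ are
linearly independent over $\C(j)$, then $m \le C M^2\log(4M)$.
\end{theorem}

\subsection{The leading coefficient of a cusp form}

\begin{lemma} \label{leading}
Let $F = a_nq^n + a_{n+1}q^{n+1} + \cdots$, with $a_n \neq 0$, be a cusp form of
weight $k>0$ on a finite index subgroup containing $T$ and $U^M$. Then
$$
|a_n| \le \|F\|\,(4M)^k\,e^{-n/M^2}.
$$
\end{lemma}

\begin{proof}
Scale $F$ so that $\|F\| = 1$. The function $F/q^n$ is holomorphic on the disc
$|q|<1$, and it is bounded by $e^{2\pi n}$ where $\im\tau = 1$. By the maximum
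principle the same bound holds for $\im\tau \ge 1$, and so
\begin{equation} \label{high}
|F(\tau)| \le e^{-2\pi n} \qquad \text{whenever } \im\tau \ge 2 .
\end{equation}

Now fix $y := 1/(4M^2)$ and consider $\tau = x+iy$. For every $x$ we have
$$
|F(\tau)| \le y^{-k/2} \le (4M)^k .
$$
On the interval $|x + 1/M| \le y$ we can do better. There
$M^2y^2 \le |M\tau+1|^2 \le 2M^2y^2$, so that
$$
|M\tau+1| \ge \frac{1}{4M}, \qquad
\im (U^M\tau) = \frac{y}{|M\tau+1|^2} \ge \frac{1}{2M^2y} = 2 .
$$
Hence, by \eqref{high},
$$
|F(\tau)| = |M\tau+1|^{-k}\,|F(U^M\tau)| \le (4M)^k e^{-2\pi n}
$$
on this interval, whose length is $2y<1$. Jensen's inequality for $F/q^n$ on
the circle $|q| = e^{-2\pi y}$ now gives
$$
\log|a_n| \le 2\pi ny + \int_{|x+1/M|\le 1/2} \log|F(x+iy)|\,dx
\le 2\pi ny + k\log(4M) - 2y\cdot 2\pi n .
$$
The right side is $k\log(4M) - \pi n/(2M^2)$, and $\pi/2 > 1$.
\end{proof}

\subsection{The box principle and proof of Theorem~\ref{bound}}

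\begin{lemma} \label{box}
Let $F_1,\ldots,F_R \in q\Z\llbracket q\rrbracket$ be linearly independent cusp
forms of weight $k>0$ on a finite index subgroup containing $T$ and $U^M$.
Suppose that $\|F_i\| \le H$ for all $i$, where $H \ge 1$. Then
$$
R \le 4M^2\log\big(2RH(4M)^k\big).
$$
\end{lemma}

\begin{proof}
Choose an integer $X$ with $RH(4M)^k < X \le 2RH(4M)^k$, and consider the $X^R$
distinct forms $\sum c_iF_i$ with $c_i \in \{0,1,\ldots,X-1\}$. The difference
of two of them has norm at most $XRH$. If its leading term is $a_nq^n$, then
$a_n$ is a nonzero integer, and Lemma~\ref{leading} gives
$$
1 \le |a_n| < X^2e^{-n/M^2}.
$$
Thus $n < 2M^2\log X$ and $|a_n| < X^2$. The first inequality shows that each
of our forms is determined by its coefficients in the range
$1 \le n < 2M^2\log X$. The second shows that, once the earlier coefficients
are fixed, the $n$th coefficient takes at most $X^2$ values. Therefore
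$X^R \le (X^2)^{2M^2\log X}$, that is, $R \le 4M^2\log X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound}]
The intersection of the stabilizers of the $g_i$ has finite index and contains
$T$ and $U^M$. Choose $w \ge 1$ such that every $\Delta^wg_i$ is a cusp form on
this group. Both $\Delta^2$ and $\Delta^2j$ are cusp forms of weight $24$ on
$\SL_2(\Z)$. Put
$$
B := \max\big(1, \|\Delta^2\|, \|\Delta^2j\|\big), \qquad
B_0 := \max\big(1, \|\Delta^wg_1\|, \ldots, \|\Delta^wg_m\|\big),
$$
and note that $B$ is an absolute constant. For $D \ge 1$, the $mD$ cusp forms
$$
\Delta^{w+2D}j^{\,l}g_i = (\Delta^wg_i)\,(\Delta^2j)^l\,(\Delta^2)^{D-l},
\qquad 1 \le i \le m, \quad 1 \le l \le D,
$$
are linearly independent over $\C$. They have integral coefficients, weight
$12w+24D$, and norm at most $B_0B^D$. By Lemma~\ref{box},
$$
mD \le 4M^2\log\big(2mD\,B_0B^D\,(4M)^{12w+24D}\big).
$$
Dividing by $D$ and letting $D\to\infty$ yields
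$m \le 4M^2\big(\log B + 24\log(4M)\big)$.
\end{proof}

\subsection{Comparison with the congruence functions}

The factor $M^2$ in Theorem~\ref{bound} is accounted for by the modular curve
$X_1(M)$, thanks to the following classical result.

\begin{theorem}[{\cite[Theorem~3.52]{Shimura}}] \label{shimura}
For $M \ge 1$ and $k \ge 2$, the space of cusp forms of weight $k$ on
$\Gamma_1(M)$ has a basis contained in $\Z\llbracket q\rrbracket$.
\end{theorem}

\begin{cor} \label{log}
The $\CC$-linear span of $\AA_M$ has dimension at most $4C\log(4M)$ over $\CC$.
\end{cor}

\begin{proof}
The modular functions fixed by $\Gamma_1(M)$ form a field whose degree over
$\C(j)$ is
$$
s := [\SL_2(\Z) : \pm\Gamma_1(M)] \ge \frac{M^2}{2}\prod_{p\mid M}(1-p^{-2})
\ge \frac{M^2}{2\zeta(2)} > \frac{M^2}{4}.
$$
Any element of this field becomes a cusp form when multiplied by a suitable
nonzero polynomial in $j$ and a high power of $\Delta$. By
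Theorem~\ref{shimura}, the field is therefore spanned over $\C(j)$ by
quotients $F/\Delta^w$, where $F \in \Z\llbracket q\rrbracket$ is a cusp form of
weight $12w$ on $\Gamma_1(M)$. These quotients lie in $\AA_M\cap\CC$, so we can
choose $h_1,\ldots,h_s \in \AA_M\cap\CC$ linearly independent over $\C(j)$.

If $g_1,\ldots,g_r \in \AA_M$ are linearly independent over $\CC$, then the
$rs$ products $g_ih_l \in \AA_M$ are linearly independent over $\C(j)$. Hence
$rs \le CM^2\log(4M)$ by Theorem~\ref{bound}.
\end{proof}

\section{Dilates} \label{sec:dilates}

\subsection{Stability under $\SL_2(\Q)$}

For integers $m, N \ge 1$ we have $m\cdot U^{Nm}(\tau) = U^N(m\tau)$.
Consequently,
\begin{equation} \label{dilate}
\text{if $T$ and $U^N$ fix $f(\tau)$, then $T$ and $U^{Nm}$ fix both $f(\tau)$
and $f(m\tau)$.}
\end{equation}

\begin{proposition} \label{stable}
If $f \in \AA_N$, then the field $K := \CC(f)$ is stable under $\SL_2(\Q)$. In
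particular, $f(n^2\tau) \in \CC(f)$ for every integer $n \ge 1$.
\end{proposition}

\begin{proof}
Let $G$ be the group of all $\sigma \in \GL_2^+(\Q)$ with $K\circ\sigma = K$.
It contains $T$ and $U^N$. Fix $n \ge 2$, and put
$$
\alpha := \begin{pmatrix} n & 0 \\ 0 & 1 \end{pmatrix}, \qquad
f_i(\tau) := f(n^i\tau), \qquad L_s := \CC(f_0,\ldots,f_s).
$$
We first show that $G$ contains a positive power of $\alpha$.

The $f_i$ are algebraic over $\CC$, so $L_s$ is spanned over $\CC$ by the
monomials in $f_0,\ldots,f_s$. By \eqref{dilate}, these monomials lie in
$\AA_{Nn^s}$. Corollary~\ref{log} therefore gives
$$
[L_s:\CC] \le 4C\log(4Nn^s).
$$
This is less than $2^s$ for large $s$, so the tower
$L_0 \subset L_1 \subset \cdots$ cannot increase at every step. Choose $s$ with
$f_{s+1} \in L_s$. Then $L_s\circ\alpha \subset L_s$, and so $L_s$ contains the
fields $K\circ\alpha^i$ for all $i \ge 0$. The finite separable extension
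$L_s/\CC$ has only finitely many intermediate fields. Hence two of the
$K\circ\alpha^i$ coincide, and $\alpha^h \in G$ for some $h \ge 1$.

It follows that $G$ contains
$$
\alpha^{-h}\,T\,\alpha^{h} = \begin{pmatrix} 1 & n^{-h} \\ 0 & 1 \end{pmatrix}
\qquad\text{and}\qquad
\alpha^{h}\,U^N\alpha^{-h} = \begin{pmatrix} 1 & 0 \\ Nn^{-h} & 1 \end{pmatrix}.
$$
Taking powers and letting $n$ vary, we obtain all upper and lower triangular
unipotent matrices over $\Q$, and these generate $\SL_2(\Q)$. The last
assertion is the case of the matrix $\mathrm{diag}(n,1/n)$.
\end{proof}

\section{A criterion for congruence} \label{sec:rows}

The remaining step involves neither integrality nor estimates.

\begin{proposition} \label{criterion}
Let $f$ be a modular function fixed by $T$, and suppose that
$f(n^2\tau) \in \CC(f)$ for every integer $n \ge 1$. Then $f$ is fixed by
$\Gamma_1(4\cdot r!)$, where $r$ is the size of the $\SL_2(\Z)$-orbit of $f$.
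\end{proposition}

\subsection{Row operations}

Multiplying a matrix on the right by $T^t$ or by $U^{Mt}$, with $t \in \Z$,
changes its bottom row $(c,d)$ by the respective moves
\begin{equation} \label{moves}
(c,d) \mapsto (c,\,d+tc), \qquad (c,d) \mapsto (c+tMd,\,d).
\end{equation}
If a function is fixed by $T$ and $U^M$, these multiplications do not affect
whether the matrix fixes the function. The next lemma is a variant of a theorem
of Fricke and Wohlfahrt~\cite{Wohlfahrt}.

\begin{lemma} \label{fricke}
If $u \in \CC$ is fixed by $T$ and $U^M$, then it is fixed by $\Gamma_1(M)$.
\end{lemma}

\begin{proof}
Choose a multiple $L$ of $M$ such that $\Gamma(L)$ fixes $u$, and let
$\gamma \in \Gamma_1(M)$ have bottom row $(c,d)$. We apply the two moves
\eqref{moves} alternately. They keep $\gamma$ in $\Gamma_1(M)$. First make $d$
prime to $L$, by taking for $t$ the product of the primes which divide $L$ but
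not $d$. Next, since $M \mid c$, we can arrange $c \equiv M \pmod L$. Then,
since $d \equiv 1 \pmod M$, we can arrange $d \equiv 1 \pmod L$. Finally we
arrange $c \equiv 0 \pmod L$. The resulting matrix is congruent to a power of
$T$ modulo $L$, so it fixes $u$.
\end{proof}

\subsection{Proof of Proposition~\ref{criterion}}

Put $e := r!$ and $N := 4e$. The matrix $U^e$ acts trivially on the orbit of
$f$, so $U^N$ fixes $f$. Two matrices in $\SL_2(\Z)$ with the same bottom row
differ on the left by a power of $T$. For coprime integers $c,d$ we may
therefore define
$$
f_{c,d} := f\circ\gamma \qquad
\text{for any $\gamma \in \SL_2(\Z)$ with bottom row $(c,d)$.}
$$
Call $(c,d)$ \emph{good} if $f_{c,d} = f$. The row $(0,1)$ is good, and the
moves \eqref{moves} with $M = N$ take good rows to good rows and can be
reversed. We must show that every coprime pair $(c,d) \equiv (0,1) \pmod N$ is
good.

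\begin{lemma} \label{powers}
Let $d \equiv 1 \pmod N$, let $n \ge 1$ be prime to $d$, and let
$\epsilon = \pm1$. Then $(\epsilon Nn^{2e},d)$ is good.
\end{lemma}

\begin{proof}
Put $m := n^2$ and $x_i := f_{\epsilon Nm^i,\,d}$ for $i \ge 0$. The moves
$(0,1) \mapsto (\epsilon N,1) \mapsto (\epsilon N,d)$ show that $x_0 = f$. We
have to prove that $x_e = x_0$.

By hypothesis, there are unique $u_l \in \CC$ such that
\begin{equation} \label{relation}
f(m\tau) = \sum_{0 \le l < [\CC(f):\CC]} u_l(\tau)\,f(\tau)^l .
\end{equation}
By \eqref{dilate}, the matrices $T$ and $U^{Nm}$ fix $f(\tau)$ and $f(m\tau)$.
They also preserve $\CC$, so by uniqueness they fix each $u_l$.
Lemma~\ref{fricke} shows that the $u_l$ are fixed by $\Gamma_1(Nm)$.

For $i \ge 1$, choose $\gamma_i \in \SL_2(\Z)$ with bottom row
$(\epsilon Nm^i,d)$. These rows are all congruent modulo $Nm$, so the
$\gamma_i$ lie in the single coset $\Gamma_1(Nm)\gamma_1$. Hence
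$v_l := u_l\circ\gamma_i$ does not depend on $i$. Moreover
$$
m\cdot\gamma_i(\tau) = \gamma_i'(m\tau), \qquad \text{where }\
\gamma_i = \begin{pmatrix} a & b \\ \epsilon Nm^i & d \end{pmatrix}, \quad
\gamma_i' := \begin{pmatrix} a & mb \\ \epsilon Nm^{i-1} & d \end{pmatrix}
\in \SL_2(\Z).
$$
Substituting $\gamma_i(\tau)$ for $\tau$ in \eqref{relation} therefore gives
$$
x_{i-1}(m\tau) = \sum_l v_l(\tau)\,x_i(\tau)^l \qquad (i \ge 1).
$$
In particular, for $i,i' \ge 1$, the equality $x_i = x_{i'}$ implies
$x_{i-1} = x_{i'-1}$.

All the $x_i$ lie in the orbit of $f$, which has $r$ elements. So two of
$x_e,\ldots,x_{e+r}$ are equal, say $x_i = x_{i+h}$ with $i \ge e$ and
$1 \le h \le r$. Descending, we find $x_t = x_{t+h}$ for all $0 \le t \le e$.
Since $h$ divides $e$, it follows that $x_0 = x_e$.
\end{proof}

Now let $(c,d) \equiv (0,1) \pmod N$ be a coprime pair. If $c = 0$, then $d=1$
because $N \ge 4$, and the row is good. Otherwise, Dirichlet's theorem provides
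a prime $p \equiv -d \pmod{c}$. By the first move, it suffices to show that
$(c,-p)$ is good.

As $N \mid c$, we have $p \equiv -1 \pmod{4e}$. Thus $\gcd(2e,p-1) = 2$, so
every square in $\F_p^\times$ is a $2e$-th power. Also $p \equiv 3 \pmod 4$, so
every element of $\F_p^\times$ is a square up to sign. The integer $c/N$ is
prime to $p$, and so there are $\epsilon = \pm1$ and $n \ge 1$ prime to $p$ with
$$
c \equiv \epsilon Nn^{2e} \pmod{Np}.
$$
The second move takes $(c,-p)$ to $(\epsilon Nn^{2e},-p)$, which is good by
Lemma~\ref{powers}. This proves Proposition~\ref{criterion}. \qed

\subsection{Proof of Theorem~\ref{main}}

Let $\vartheta := \sum_{n\in\Z}q^{n^2}$. Its square is a modular form of weight
one on $\Gamma_1(4)$. It has no zeros on $\H$, by Jacobi's product formula, and
it is a unit in $\Z\llbracket q\rrbracket$. Given $f$, $k$ and $N$ as in the
theorem, the function
$$
g(\tau) := f(N\tau)\,\vartheta(\tau)^{-2k} \in \Z\llbracket q\rrbracket
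$$
is therefore a modular function which is holomorphic on $\H$. It is fixed by
$T$, and its stabilizer, having finite index, contains some $U^M$ with
$M \ge 1$. Thus $g \in \AA_M$. By Proposition~\ref{stable} we have
$g(n^2\tau) \in \CC(g)$ for all $n \ge 1$, and then
Proposition~\ref{criterion} shows that $g \in \CC$. Hence
$f(\tau) = g(\tau/N)\,\vartheta(\tau/N)^{2k}$ transforms with weight $k$ under a
congruence subgroup. \qed

\begin{remark}
The paper \cite{CDT} contains more than Theorem~\ref{main}. Its holonomy bound
applies to power series which are not known in advance to be algebraic, and
this is used there to treat vector-valued modular forms. We have not reproved
those further results.
\end{remark}

\end{document}
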